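\documentclass{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\BZ{\mathbb Z}
\def\BC{\mathbb C}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\f{\mathfrak f}
\def\E{\mathcal E}
\def\O{\mathcal O}
\def\cL{\mathcal L}
\def\e{\epsilon}
\def\La{\Lambda}
\def\pt{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{A negative answer to the Round Handle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Round Handle Problem of Freedman and Krushkal asks whether a link with vanishing linking numbers becomes topologically slice once a round handle is attached to the 4-ball along a meridian and a longitude of each component. We show that the answer is no. A counterexample is obtained from the Borromean rings by replacing one component with twelve parallel copies.
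\end{abstract}

\maketitle

\section{Introduction}

Many questions about topological 4-manifolds can be turned into questions about slicing links. One draws the singularities that need to be removed in a handle diagram, and is left with an explicit link which ought to bound disjoint disks in an explicit 4-manifold. A particularly simple question of this kind was proposed by Freedman and Krushkal \cite{FK}, and developed by Kim, Powell and Teichner \cite{KPT}.

Let $L=L_1\cup\dots\cup L_r$ be an oriented link in $S^3$ with vanishing linking numbers. Let $l_i$ be a $0$-framed parallel of $L_i$, and let $m_i$ be a meridian of $L_i$, so small that it does not link $l_i$.

\begin{definition}
$R(L)$ is the oriented 4-manifold obtained from $D^4$ by attaching, for each $i$, a {\em round handle} $S^1\times D^2\times[-1,1]$ along the $0$-framed curves $m_i$ and $l_i$. We allow either relative orientation of these two curves. The link $L$ is {\em round handle slice} if its components bound disjoint locally flat disks in $R(L)$.
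\end{definition}

Nothing is required of the homotopy classes or the framings of the disks. The {\em Round Handle Problem} asks whether every link with vanishing linking numbers is round handle slice. The test cases are the generalized Borromean rings, which arise from the Hopf link by Bing doubling and taking parallel copies.

A positive answer would follow from the surgery and $s$-cobordism conjectures for free groups \cite{FK,KPT}. Two recent preprints of OpenAI \cite{O1,O2} give counterexamples to disk embedding, so these conjectures cannot both hold. Since the implication runs in the other direction, this does not decide the problem. In the smooth category there are counterexamples due to Lidman, Miller and Ray \cite{LMR}. In the topological category, where the problem was posed, we know of no earlier one.

Let $B_n=L_1\cup\dots\cup L_{n+2}$ be the Borromean rings with the third component replaced by $n$ parallel $0$-framed copies $L_3,\dots,L_{n+2}$. It is one of the generalized Borromean rings.

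\begin{theorem}\label{thm.main}
For $n\geq 12$, the link $B_n$ is not round handle slice.
\end{theorem}

The obstruction depends only on the boundary of the would-be disk exterior, which is easy to describe.

\begin{definition}\label{def.M}
Fix signs $\e_i$ and integers $f_i$. The closed 3-manifold $M(L;\e,f)$ is obtained from the exterior of $L\cup l_1\cup\dots\cup l_r$ by gluing the boundary torus of $l_i$ to that of $L_i$, so that
$$
\text{longitude of }l_i\longmapsto \nu_i^{\e_i},\qquad
\text{meridian of }l_i\longmapsto \lambda_i^{\e_i}\nu_i^{f_i}.
$$
Here $\nu_i,\lambda_i$ are the meridian and longitude of $L_i$. The $r$ glued tori are dual to a map $\phi:M(L;\e,f)\to\vee^rS^1$. We write $F$ for the free group $\pi_1(\vee^rS^1)$.
\end{definition}

\begin{theorem}\label{thm.bound}
Let $n\geq12$ and $r=n+2$, and let $\e,f$ be arbitrary. There is no compact oriented topological 4-manifold $W$ with boundary $M(B_n;\e,f)$ such that $\phi$ extends to a $\BC[F]$-homology equivalence $W\to\vee^rS^1$.
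\end{theorem}

The outline of the proof is taken from \cite{O1,O2}. One cuts $W$ along disjoint 3-manifolds, the {\em walls}, and attaches to each wall its Chern--Simons potential. A signed sum of the potentials vanishes on a formal submanifold. One replaces the potentials by algebraic ones, reduces modulo a large prime, and studies the class of this submanifold in a truncated de Rham complex. All of these ideas, and Lemma \ref{lem.alg}, belong to those papers. We prove the versions we need, and do not rely on their theorems.

In \cite{O1,O2} the contradiction comes from a long list of conjugated triple commutators, which are built into the 4-manifold and give monomial relations. The manifold $R(L)$ contains no such list, and two further ingredients take its place. First, we obtain a relation from the tori of the $n$ parallel round handles, whose holonomies we choose so that these handles contribute nothing to the potential. This relation is not monomial. Second, we use the acyclicity of $W$ over the whole free group ring to triangularize the gluing data. This reduces the obstruction to a statement about lattices of rank four, for which our relation is enough; see Theorem \ref{thm.alg}.

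The first ingredient needs the parallel copies. We do not decide whether the Borromean rings themselves are round handle slice.

\section{Proofs}

Throughout, $G=\mathrm{SL}_2(\BC)$, $\g$ is its Lie algebra, and $\kappa(X,Y)=\tr XY$. An element $g\in G$ near $1$ is a scalar multiple of $1+\hat g$ for a unique $\hat g\in\g$, its {\em Cayley coordinate}. The Cayley coordinate of $g^{-1}$ is $-\hat g$. The maximal ideal of a local ring is denoted by $\m$, and $(a)$ is the ideal generated by the components of a vector or matrix $a$.

\subsection{Theorem \ref{thm.bound} implies Theorem \ref{thm.main}}

Suppose that $L$ bounds disjoint locally flat disks $D_j$ in $R=R(L)$. They have normal bundles \cite[\S9.3]{FQ}. Let $W$ be their exterior.

Collapsing $D^4$ shows that $R\simeq\vee^r(S^1\vee S^2)$. A basis of $H_2(R;\BZ[F])$ is given by the spheres $\sigma_i$ obtained by capping the core annulus of the $i$th round handle in $D^4$. All linking numbers and framings among the $m_i$ and $l_j$ vanish, so the equivariant intersection numbers $\sigma_i\cdot\sigma_j$ vanish. Hence $\sigma_i\cdot D_j$ may be computed after replacing $D_j$ by a singular disk in $D^4$. It is $0$ for $i\neq j$, and lies in $\pm F$ for $i=j$.

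Thus $H_2(R;\BZ[F])\to H_2(R,W;\BZ[F])\cong\BZ[F]^r$ is an isomorphism. The pair $(R,W)$ has no other homology, so $W\to R\to\vee^rS^1$ is a $\BZ[F]$-homology equivalence.

It remains to identify $\pt W$. Take a tubular neighborhood of $L_i$ which contains $m_i$ and misses $l_i$. Removing neighborhoods of $L_i$ and $m_i$ leaves the product of a pair of pants with a circle. The circle is $\nu_i$, and is also the longitude of $m_i$. The integral surgery on $L_i$ turns this piece into $T^2\times[0,1]$, through which the meridian of $m_i$ becomes $\lambda_i^{\pm1}\nu_i^{f_i}$ for some $f_i$. The round handle identifies the longitudes of $l_i$ and $m_i$ up to sign, and likewise their meridians. The gluing reverses the boundary orientations, which forces the two signs in Definition \ref{def.M} to agree. So $\pt W=M(L;\e,f)$, and the map to $\vee^rS^1$ restricts to $\phi$. \qed

\subsection{Beginning the proof of Theorem \ref{thm.bound}}\label{sub.begin}

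Assume that $W$ exists. Make its map to $\vee^rS^1$ transverse to the midpoints of the first two circles \cite[\S9.5]{FQ}. The map is onto on $\pi_1$, so Stallings' binding tie argument \cite{St} lets us make both preimages connected.

Choose six indices $k\geq3$ with the same sign $\e_k$. Pass to the double cover $W'\to\Gamma$ in which exactly these six circles are unwrapped. The graph $\Gamma$ has two vertices $0,1$. The first two circles lift to four loops, indexed by $e=(i,v)\in\E=\{1,2\}\times\{0,1\}$. Let $\Gamma_0$ be the connected graph formed by all the other edges. Over the midpoint of the loop $e$ lies a connected wall $Y_e$, bounded by a torus $T_e$.

Cut $W'$ along the four walls. The result is a connected 4-manifold $V$ with a map to $\Gamma_0$, and its boundary is a union along tori
$$
\pt V=Z\cup C_0\cup C_1\cup\bigcup_{e\in\E}(Y_e^+\cup Y_e^-).
$$
The pieces are as follows.
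\begin{itemize}
\item $C_v$ is a copy of the exterior of $L_1,l_1,L_2,l_2$ and the third Borromean component. We write $\mu_v,\lambda_v$ for the meridian and longitude of that third component.
\item $Y^\pm_{(i,v)}$ are two copies of the wall, attached to $C_v$ along the tori of $L_i$ and $l_i$. We decide below which is which.
\item $Z$ consists of two copies of the exterior of $\bigcup_{k\geq3}(L_k\cup l_k)$ in a solid torus, glued according to $\Gamma_0$. Each copy is the product of a planar surface with the circle $\lambda_v$.
\end{itemize}
We put a base point on each of the two tori $Z\cap C_v$. Let $\ell_v$ be the Cayley coordinate of the holonomy of $\lambda_v$, and let $\ell=(\ell_0,\ell_1)$.

\begin{lemma}\label{lem.rho}
There is a $G$-connection $\rho$ on $\Gamma_0$ with the following property. Let $z$ be local coordinates at $\rho$ on the space of connections on $\Gamma_0$. Near the pullback of $\rho$, the scheme of based flat connections on $Z$ is the subscheme of $(\ell,z)$-space defined by the ideal $(\ell)^2$. On it, the holonomies of $\mu_0,\mu_1$ are trivial when $\ell=0$, and have no linear terms.
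\end{lemma}

\begin{proof}
Orient each edge $h$ of $\Gamma_0$ from the vertex $h'$ carrying its $l_k$-torus to the vertex $h''$ carrying its $L_k$-torus. Let $t_h$ be its holonomy, and put $T_h=\Ad t_h\in\mathrm{SO}(\g)$. By Definition \ref{def.M}, the meridians of these two tori have holonomies
$$
t_h^{-1}\lambda_{h''}^{\e_h}t_h\,\lambda_{h'}^{\e_hf_h}
\qquad\text{and}\qquad t_h\lambda_{h'}^{\e_h}t_h^{-1}.
$$
After eliminating the meridians, the remaining equations are
\begin{equation}\label{eq.torus}
[\ell_{h''},T_h\ell_{h'}]=0\qquad\text{for all }h.
\end{equation}
Since $\mu_v$ is the product of the meridians over $v$, it is trivial when $\ell=0$, and its linear part is
\begin{equation}\label{eq.mu}
\sum_{h''=v}\e_hT_h\ell_{h'}+\sum_{h'=v}\e_h(T_h^{-1}\ell_{h''}+f_h\ell_v).
\end{equation}
By Nakayama's lemma, it suffices to choose the $T_h$ so that \eqref{eq.mu} vanishes and the components of \eqref{eq.torus} span all quadratic forms in $\ell$.

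Twelve edges join the two vertices, all with the same sign. Let the $T_h$ for the six edges from $0$ to $1$, together with the $T_h^{-1}$ for the other six, be the twelve rotations of a regular tetrahedron. These sum to zero, so \eqref{eq.mu} involves only $\ell_v$. They span $\mathrm{End}(\g)$, so \eqref{eq.torus} gives every product of a component of $\ell_0$ with a component of $\ell_1$.

At each vertex, $\Gamma_0$ has at least six loops. Fix an orthonormal basis of $\g$. For $j=1,2,3$, assign to two of the loops rotations about the $j$th axis, through complex angles $\theta_j,\theta_j'$ with nonzero sines. Assign the identity to any further loops. If $\e,\e'$ are the signs of the two loops, then $\gamma_j=2\e\cos\theta_j+2\e'\cos\theta_j'$ can be given any value. The operator in \eqref{eq.mu} is diagonal, and its entries are $\gamma_2+\gamma_3$, $\gamma_1+\gamma_3$, $\gamma_1+\gamma_2$ plus constants. So we can make it vanish.

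Finally, write $\ell_v=(x_1,x_2,x_3)$. For a rotation about the first axis with nonzero sine, the components of \eqref{eq.torus} span $x_2^2+x_3^2$, $x_1x_2$ and $x_1x_3$. The three axes together give all quadratic forms in $\ell_v$.
\end{proof}

Fix this $\rho$ and pull it back to $V$. It is trivial on the $C_v$ and on the walls. Cohomology with coefficients in $\g$ is twisted by $\Ad\rho$.

The map $W'\to\Gamma$ induces isomorphisms on cohomology with coefficients in every complex local system on $\Gamma$. Extend $\g\otimes\BC^N$ from $\Gamma_0$ to $\Gamma$, with arbitrary holonomies $1\otimes\tau_e$, $\tau_e\in\mathrm{GL}_N(\BC)$, on the four loops. Let $r^\pm$ be restriction to the $Y_e^\pm$. Comparing the Mayer--Vietoris sequences of $W'$ and $\Gamma$ gives isomorphisms
\begin{align}
r^+-\tau r^-&:\bigl(H^1(V;\g)/H^1(\Gamma_0;\g)\bigr)\otimes\BC^N
\xrightarrow{\ \cong\ }\bigoplus_eH^1(Y_e;\g)\otimes\BC^N,\label{eq.H1}\\
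r^+-r^-&:H^2(V;\g)\xrightarrow{\ \cong\ }\bigoplus_eH^2(Y_e;\g).\label{eq.H2}
\end{align}
The same holds with $\BC$ in place of $\g$.

The longitudes of $L_i$ and $l_i$ form a basis of $H_1(T_e)$, and each is null-homologous in $C_v$ on its own side. By \eqref{eq.H1}, every class in $H^1(Y_e;\BC)$ is therefore a difference of two classes, each vanishing on one of the longitudes. The image of $H^1(Y_e;\BC)$ in $H^1(T_e;\BC)$ is a line, so exactly one longitude is rationally null-homologous in $Y_e$. Call it $\beta_e$, call the other one $\alpha_e$, and let the $+$ side be the one where $\beta_e$ is the longitude. Modulo the longitude, the meridian is then $\alpha_e^{\pm1}$ on the $+$ side and $\beta_e^{\pm1}$ on the $-$ side.

Let $U_e\subset H^1(Y_e;\g)$ consist of the classes vanishing on $T_e$, and let $U=\bigoplus U_e$. The map $r^-$ takes values in $U$. So $r^+-r^-$ identifies the classes $w$ such that $r^+w\in U$ with $U$ itself. Under this identification,
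\begin{equation}\label{eq.s}
r^+=s,\qquad r^-=s-1
\end{equation}
for an endomorphism $s$ of $U$.

\begin{definition}
An endomorphism of $U=\bigoplus U_e$ is {\em triangular} if, in some ordered basis which is a union of bases of the $U_e$, its matrix is upper triangular with diagonal entries in $\{0,1\}$.
\end{definition}

The next lemma is a form of Sheiham's description of the Seifert modules with trivial Blanchfield module \cite{Sh}. We prove it by expanding a logarithmic determinant in cyclic words, as is done for the noncommutative Alexander polynomial of a boundary link \cite{Fa,GL,GK}.

\begin{lemma}\label{lem.tri}
The endomorphism $s$ is triangular.
\end{lemma}

\begin{proof}
By \eqref{eq.H1}, the polynomial $\det(s-\tau(s-1))$ has no zero on $\mathrm{GL}_N(\BC)^4$, and it equals $1$ at $\tau=1$. So it is $\prod_e\det(\tau_e)^{k_e}$. Taking scalar $\tau_e$ shows that $k_e$ is independent of $N$, and that $0\leq k_e\leq\dim U_e$. Put $\tau_e=1-X_e$ and $s'=1-s$, and let $\pi_e$ be the projection to $U_e$. Then
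$$
\det\Bigl(1-\sum_e\pi_es'\otimes X_e\Bigr)=\prod_e\det(1-X_e)^{k_e}.
$$
Take logarithms. Traces of distinct cyclic words in the $X_e$ are linearly independent for large $N$. Hence $\tr(\pi_{e_1}s'\cdots\pi_{e_j}s')$ equals $k_e$ if all indices equal $e$, and equals $0$ if the indices are not all equal.

Thus $U$, as a module over the free algebra on $s'$ and the $\pi_e$, has the character of a sum of one-dimensional modules on which $s'$ is $0$ or $1$. In characteristic zero, these must be its composition factors. A composition series is invariant under the $\pi_e$, and gives the required basis.
\end{proof}

\subsection{Chern--Simons potentials}

This section does not depend on the previous one. It gives a combinatorial construction of the Chern--Simons functional \cite{CS} near a flat connection. The deformation theory is standard; compare \cite{GM}.

Let $K$ be a finite simplicial complex with a spanning forest $\f$, and let $\rho$ be a flat connection which is trivial on $\f$. A {\em connection} over a local $\BC$-algebra assigns to the edges matrices $g_{vw}=g_{wv}^{-1}$ of determinant one, equal to $1$ on $\f$ and to $\rho$ modulo $\m$. Its {\em curvature} is the 2-cochain of Cayley coordinates of the holonomies around triangles. Let $I$ be the ideal generated by the curvature.

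If $J\supset I$ is a proper ideal, the curvature is a cocycle modulo $\m J$, and defines a class
$$
o\in H^2(K;\g)\otimes J/\m J.
$$
This class is natural, and is unchanged when the connection is changed modulo $J$.

At $\rho$, the differential of the curvature has image the coboundaries $B^2(K;\g)$. Choose a projection onto $B^2(K;\g)$ and set the projected curvature equal to zero. This defines the germ of a smooth algebraic variety, which we call a {\em chart} of $K$. It contains the scheme of flat connections, and its tangent space is $H^1(K,\f;\g)$. On it $I\subset\m^2$, and the components of $o$ span $I/\m I$.

\begin{lemma}\label{lem.theta}
To a $j$-chain $c$ of $K$ one can associate, linearly, a formal $(4-j)$-form $\Theta_c$ on the space of connections, so that $d\Theta_c=\Theta_{\pt c}$. It depends only on the edges of $c$, and it is algebraic modulo every power of $I$. Up to nonzero universal constants, the following hold.
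\begin{itemize}
\item[(a)] If $j=4$, then $\Theta_c\in I^2$.
\item[(b)] If $j=3$, the coefficients of $\Theta_c$ lie in $I$. If the value $\xi_0$ of a vector field $\xi$ at $\rho$ is a cocycle vanishing on the edges of $\pt c$, then $\Theta_c(\xi)\equiv\langle\kappa(o\cup\xi_0),c\rangle\bmod\m I$.
\item[(c)] If $c$ is a 2-cycle and $\xi,\xi'$ are cocycles at a flat connection, then $\Theta_c(\xi,\xi')=\langle\kappa(\xi\cup\xi'),c\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
On a simplex with barycentric coordinates $x_v$, form the block matrix $Q=(g_{vw}x_w)$, where $g_{vv}=1$. Then $Q^2\equiv Q\bmod I$, so the iteration $Q\mapsto3Q^2-2Q^3$ converges $I$-adically to an idempotent $\Pi$. Let $\mathcal R=\Pi\,d\Pi\,d\Pi$, where $d$ acts on both the $x_v$ and the edge variables. The form $\tr\mathcal R^2$ is closed.

On the face $x_w=0$, the $w$th block column of $\Pi$ vanishes, and deleting the $w$th row and column leaves the idempotent of that face. So the forms $\tr\mathcal R^2$ agree on common faces. Put $\Theta_c=\pm\int_c\tr\mathcal R^2$, with signs depending on $j$ chosen so that Stokes' theorem reads $d\Theta_c=\Theta_{\pt c}$.

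Let $\mathcal R^{i,2-i}$ be the part of $\mathcal R$ of degree $i$ along the simplex, and call one vertex $0$. For a flat connection, $\Pi=\iota\varpi$, where $\iota$ is the column $(g_{v0})$, $\varpi$ is the row $(g_{0w}x_w)$, and $\varpi\iota=1$. In the frame $\iota$, the form $\mathcal R$ is the curvature of $\varpi\,d\iota=\sum x_wg_{0w}dg_{w0}$. Hence $\mathcal R^{2,0}\equiv0\bmod I$. Moreover, $\mathcal R^{1,1}$ evaluated on a cocycle is, up to sign, the Whitney form of that cocycle.

To compute $\mathcal R^{2,0}$ modulo $I^2$, conjugate so that $g_{0v}=1$, and write $g_{vw}=1+N_{vw}$. Then $Q=\iota\varpi+\delta$ with $\delta=(N_{vw}x_w)$. In the frame $\iota+(1-\iota\varpi)\delta\iota$, the connection form along the simplex is
$$
-d\varpi\,\delta\,\iota=\sum_{v<w}N_{vw}(x_vdx_w-x_wdx_v).
$$
Its differential is the Whitney form of the curvature cochain. The three claims follow by expanding $\tr\mathcal R^2$, since the product of Whitney forms represents the cup product.
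\end{proof}

Let $T$ be an oriented triangulated torus with a basis $\alpha,\beta$. Assume that $\f$ meets $T$ in a tree and that $\rho$ is trivial on $T$. Write each edge as a word in $\alpha,\beta$. A connection on $T$ is {\em standard} if it is obtained by substituting two matrices $A,B$ in these words. Flat connections are standard.

By Lemma \ref{lem.theta}(c), $\Theta_T$ is a symplectic form on the formal space of pairs $(A,B)$, and $\{A=1\}$, $\{B=1\}$ are transverse Lagrangians. The formal Darboux theorem gives $\g$-valued coordinates $a,b$ with
$$
\Theta_T=\kappa(da\wedge db),\qquad (a)=(A-1),\qquad (b)=(B-1).
$$
After the cotangent lift of a change of the coordinate $b$, we may assume that
\begin{equation}\label{eq.darboux}
b=\hat B\ \text{ on }\{A=1\},\qquad a=c_0\hat A+O(\hat A^2)\ \text{ on }\{B=1\},
\end{equation}
for a constant $c_0\neq0$.

Now let $Y$ be a compact oriented 3-manifold whose oriented boundary is $\sum\pm T_j$, with each $T_j$ as above. On the space of connections which are standard on $\pt Y$, the form $\Theta_Y+\sum\pm\kappa(b_j,da_j)$ is closed. Its primitive $P_Y$ vanishing at $\rho$ is the {\em potential} of $Y$. Potentials add when manifolds are glued along tori. On a chart of $Y$, we change the connection modulo $I$ to make it standard on $\pt Y$.

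\begin{lemma}\label{lem.pot}
{\rm(a)} Suppose that two connections, standard on $\pt Y$, are flat modulo an ideal $J$, are congruent modulo $J$, and have the same $a_j$. Then their potentials agree modulo $J^2$.

{\rm(b)} Suppose that each component of $\f$ meets exactly one $T_j$, and that the image of $H^1(Y,\f;\g)$ in $H^1(\pt Y;\g)$ is the space of classes vanishing on all $\beta_j$. Then $a=(a_j)$ extends to coordinates on a chart. For any such coordinates $(a,y)$,
$$
P_Y\in\m^3,\qquad (\pt_yP_Y)=I,\qquad \pt_{a_j}P_Y\equiv\pm b_j\bmod I.
$$
\end{lemma}

\begin{proof}
We have $dP_Y\equiv\sum\pm\kappa(b_j,da_j)\bmod I$, so (a) follows from Taylor's formula. In (b) we have $b_j\in\m^2$, and only the inclusion $I\subset(\pt_yP_Y)$ needs proof. The $y$-directions at the origin form the space $H^1(Y,\f\cup\pt Y;\g)=H^1(Y,\pt Y;\g)$, which is dual to $H^2(Y;\g)$. By Lemma \ref{lem.theta}(b), the derivatives $\pt_yP_Y$ therefore give all the components of $o$. These span $I/\m I$.
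\end{proof}

The following replacement lemma, and its proof by symbolic powers, are due to \cite{O1}.

\begin{lemma}\label{lem.alg}
Let $O$ be the local ring of a smooth complex variety at a point, with coordinates $y$, and let $I\subset\m$ be an ideal. Let $P\in\hat O$ vanish at the origin. Suppose that its first derivatives lie in $I\hat O$, and in $O+I^N\hat O$ for all $N$. Then $P\in O+I^N\hat O$ for all $N$.
\end{lemma}

\begin{proof}
Let $J=\sqrt I$. The ideal $J\hat O$ is radical, and $P$ is constant along every formal arc in its zero set. So $P\in J\hat O$.

Let $J_k\subset O$ consist of the functions whose derivatives of order $<k$ lie in $J$. Taking derivatives of order $k$ gives an $O$-linear map $\sigma_k:J_k\to\bigoplus O/J$ with kernel $J_{k+1}$. By induction and flatness, $J_k\hat O$ has the same description inside $\hat O$.

Suppose that $P-P'\in J_k\hat O$, with $P'\in O$ and $k\geq1$. By hypothesis, $\sigma_k(P-P')$ lies in $\bigoplus O/J$. By faithful flatness, it equals $\sigma_k(P'')$ for some $P''\in J_k$. Then $P-P'-P''\in J_{k+1}\hat O$.

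Finally, $J_k$ is the $k$th symbolic power of $J$, by the Zariski--Nagata theorem. By \cite{ELS} it lies in $J^N$ once $k\geq N\dim O$, and so it lies in any given power of $I$ for large $k$.
\end{proof}

\subsection{An algebraic obstruction}

This section is also independent of the topology. For $e\in\E$, let $U_e$ be a finite-dimensional complex vector space, and let $U=\bigoplus U_e$. Let $P_e:U_e\to\BC$ and $q_e:U_e\to\g$ be algebraic germs at $0$, of order at least $3$ and $2$ respectively. Let $a_e,b_e$ be $\g$-valued variables, and put
\begin{align*}
\mathcal A&=\BC[a_e:e\in\E]\Big/\sum_e(a_e)^2,\\
\Psi(a,y^+,y^-)&=\sum_e\bigl(P_e(y_e^+)+\kappa(a_e,q_e(y_e^+))-P_e(y_e^-)\bigr),\\
\Phi(a,b)&=[u_{(1,0)},u_{(2,0)}]\otimes[u_{(1,1)},u_{(2,1)}]\in\g\otimes\g.
\end{align*}
Here $u_e=c_ea_e+c_e'b_e+c_e''[a_e,b_e]$, for constants with $c_ec_e'\neq0$.

\begin{theorem}\label{thm.alg}
Let $s$ be a triangular endomorphism of $U$, and let $x$ be a $U$-valued variable. There are no series $y^\pm(a,x)\in U\otimes\mathcal A[[x]]$ such that
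\begin{itemize}
\item[(a)] $y^+(0,x)=sx+O(x^2)$ and $y^-(0,x)=(s-1)x+O(x^2)$;
\item[(b)] $\Psi(a,y^+,y^-)=0$;
\item[(c)] the components of $\Phi(a,q(y^-))$ lie in the ideal generated by $(\pt_{y^\pm}\Psi)(a,y^+,y^-)$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that such series exist.

\smallskip
{\em Step 1: reduction modulo $p$.} Conditions (b) and (c) are finitely many algebraic equations for the $y^\pm$ and for the coefficients expressing the ideal membership. By Artin approximation \cite[Theorem 1.10]{Ar}, they have a solution in algebraic power series with the same linear terms. The coefficients of finitely many algebraic power series lie in a finitely generated subring of $\BC$. So we may specialize all the data to a field $k$ of characteristic $p\geq5$, keeping $s$ triangular and $c_ec_e'\neq0$.

We use the coordinates $y_j$ of a basis in which $s$ is triangular, and an orthonormal basis of $\g=\mathfrak{sl}_2(k)$. Put $\O=k[[\hbar]]$ and $\mathcal K=k((\hbar))$.

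\smallskip
{\em Step 2: the lattices of one wall.} Fix $e$ and omit it from the notation. Let $\Omega$ be the de Rham complex of $k[y]/(y_j^p)$. Its cohomology $H$ is the exterior algebra on the classes $\theta_j=[y_j^{p-1}dy_j]$. Let $\int$ extract the coefficient of $\prod y_j^{p-1}dy_j$. It vanishes on exact forms. Define three finite free complexes over $\O$, in which $d$ acts on $y$ only:
\begin{align*}
C^+&=\Omega\otimes\O[a_1,a_2,a_3]/(a)^2,& D&=\hbar d+d\bigl(P+{\textstyle\sum}a_iq_i\bigr)\wedge,\\
C^0&=\Omega\otimes\O,& D&=\hbar d-dP\wedge,\\
C^-&=C^0\oplus{\textstyle\bigoplus_{i=1}^3}C^0\eta_i,& D(\omega\eta_i)&=(D\omega)\eta_i-dq_i\wedge\omega.
\end{align*}
Here the $\eta_i$ are symbols of degree zero. One checks directly that
$$
b_i:C^0\to C^-,\qquad b_i\omega=q_i\omega+\hbar\,\omega\eta_i,
$$
is a chain map, and that the pairing $C^+\times C^-\to\O$ given by
$$
\Bigl\langle\omega+\sum a_i\omega_i,\ \omega'+\sum\omega_i'\eta_i\Bigr\rangle
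=\int\omega\wedge\omega'+\sum\int\omega_i\wedge\omega_i'
$$
descends to cohomology.

Over $\mathcal K$ these complexes can be untwisted. Let $E$ be the product, over the terms $t$ of $P$, of $\sum_{j<p}(-t/\hbar)^j/j!$. A monomial $t$ of degree at least two satisfies $t^{p-1}dt=0$ in $\Omega$. Hence $\hbar\,dE=-E\,dP$. So multiplication by
$$
E^+=E\cdot\Bigl(1-\sum a_iq_i/\hbar\Bigr),\qquad\text{respectively by}\qquad E^{-1},
$$
carries the differential $\hbar d$ to that of $C^+$, respectively $C^0$. Also, $C^-=C^0\oplus\bigoplus b_iC^0$ over $\mathcal K$. We obtain identifications
$$
H(C^+)\otimes\mathcal K=H\otimes\mathcal K\{1,a_1,a_2,a_3\},\qquad
H(C^-)\otimes\mathcal K=H\otimes\mathcal K\{1,b_1,b_2,b_3\},
$$
where braces denote linear span, and $H(C^0)\otimes\mathcal K=H\otimes\mathcal K\{1\}$. The pairing becomes the product of the pairing $\int$ on $H$ with
\begin{equation}\label{eq.pair}
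\langle1,1\rangle=1,\qquad\langle1,b_j\rangle=\langle a_i,1\rangle=0,\qquad\langle a_i,b_j\rangle=\hbar\,\delta_{ij}.
\end{equation}
Let $\La^+,\La^0,\La^-$ be the images of the cohomology over $\O$ in these three spaces. They are lattices, and they satisfy
$$
a_i\La^+\subset\La^+,\qquad \La^0\subset\La^-,\qquad b_i\La^0\subset\La^-,\qquad\langle\La^+,\La^-\rangle\subset\O.
$$

\smallskip
{\em Step 3: a cycle.} By (a), the map $x\mapsto(y^+,y^-)$ embeds a formal submanifold over $\mathcal A$. It is cut out by functions $g_j$, $1\leq j\leq\dim U$, whose linear parts at $a=0$ we may take to be the components of $(s-1)y^+-sy^-$. Consider
$$
\zeta=\bigwedge_jg_j^{p-1}dg_j\ \in\ \bigotimes_e(C_e^+\otimes C_e^0).
$$
The differential of this complex is $\hbar d+d\Psi\wedge$. In the truncated ring, every element of the maximal ideal has zero $p$th power. So $\zeta$ is killed by each $g_j$ and each $dg_j$. By (b) we have $\Psi\in(g)$, and therefore $d\Psi\wedge\zeta=0$. Since $d\zeta=0$, we get $D\zeta=0$.

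Let us compute the class of $\zeta$. The function $\prod_eE_e^+(y_e^+)E_e(y_e^-)^{-1}$ has zero differential on the truncation of $\{g=0\}$, so it is independent of $x$ there. It agrees with $\exp(-\Psi/\hbar)$ in degrees less than $p$, and the maximal ideal of $\mathcal A$ has zero fifth power. Evaluating at $x=0$, we see that it equals $1$ on $\{g=0\}$. So untwisting does not change $\zeta$.

The Cartier map $g\mapsto[g^{p-1}dg]$ is additive \cite[\S7]{Ka}, and it kills every monomial in $a,y$ other than the $y_j$. Thus $[\zeta]=v\otimes1$, where
\begin{equation}\label{eq.v}
v=\bigwedge_j\sum_i\bigl((s-1)_{ji}^p\,\theta_i^+-s_{ji}^p\,\theta_i^-\bigr)
\end{equation}
and the $p$th powers are taken entrywise.

Each monomial of $\Phi(a,b)$ contains at most one component of each $b_e$. So the components of $\Phi(a,b)\zeta$ are well-defined cycles in $\bigotimes(C_e^+\otimes C_e^-)$. Modulo $\hbar$ they are the components of $\Phi(a,q(y^-))\zeta$. By (c), each of these has the form $\xi(\Psi)\zeta$ for a vector field $\xi$, and
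$$
\xi(\Psi)\zeta=d\Psi\wedge\iota_\xi\zeta\equiv D(\iota_\xi\zeta)\bmod\hbar.
$$
So the classes of these cycles are divisible by $\hbar$. The K\"unneth formula over $\O$, whose Tor terms are torsion, now gives
\begin{equation}\label{eq.int}
v\otimes1\in\bigotimes_e(\La_e^+\otimes\La_e^0),\qquad
v\otimes\Phi\in\hbar\bigotimes_e(\La_e^+\otimes\La_e^-).
\end{equation}
The second statement is meant for each component of $\Phi$.

\smallskip
{\em Step 4: lowest terms.} Give $\theta_j^\pm$ the weight $2^j$, so that distinct monomials of each $H_e$ have distinct weights. Since $s$ is triangular, the $j$th factor of \eqref{eq.v} is $-\theta_j^+$ or $-\theta_j^-$, plus terms of greater weight. So $v$ has a unique term of lowest weight. It is $\pm\bigotimes_e(v_e^+\otimes v_e^-)$, where $v_e^+$ and $v_e^-$ are {\em complementary} monomials of $H_e$.

Consider the elements of $\La_e^+$ which involve no monomial of smaller weight than $v_e^+$. Their coefficients at $v_e^+$ form a lattice $\cL_e^+\subset\mathcal K\{1,a_1,a_2,a_3\}$. Define $\cL_e^0$ and $\cL_e^-$ in the same way, using $v_e^-$. Choose bases of the lattices $\La$ adapted to the weight filtrations, and take lowest terms in \eqref{eq.int}. This gives
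\begin{equation}\label{eq.int2}
1\in\bigotimes_e(\cL_e^+\otimes\cL_e^0),\qquad\Phi\in\hbar\bigotimes_e(\cL_e^+\otimes\cL_e^-).
\end{equation}
The four inclusions at the end of Step 2 hold for the lattices $\cL$, with the pairing \eqref{eq.pair}. For the last inclusion, note that only complementary monomials pair nontrivially, so terms of greater weight do not contribute.

Multiply $\cL_e^0$ and $\cL_e^-$ by a power of $\hbar$, and $\cL_e^+$ by its inverse, to arrange that $\cL_e^0=\O\cdot1$. Then $1,b_i\in\cL_e^-$. Let $\hbar^{n_e}\cdot1$ be primitive in $\cL_e^+$. The pairing gives $n_e\geq0$, and \eqref{eq.int2} gives $\sum n_e\leq0$. So every $n_e$ is zero, and $1,a_i\in\cL_e^+$.

\smallskip
{\em Step 5: the contradiction.} Fix $e$ again, and put
$$
N^+=\{X\in\g:\kappa(X,a)\in\hbar\cL^+\},\qquad N^-=\{X\in\g:\kappa(X,b)\in\hbar\cL^-\}.
$$
If $X\in N^+$ and $X'\in N^-$, then \eqref{eq.pair} gives $\kappa(X,X')/\hbar\in\O$. Since $\kappa(X,X')\in k$, it vanishes. So $N^+\cap N^-$ is isotropic, and the space
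$$
\g_e=(N^+)^\perp+(N^-)^\perp=(N^+\cap N^-)^\perp
$$
has dimension at least two.

Pairing with $1$ gives a functional $\chi^+$ on $\cL^+/\hbar\cL^+$ with $\chi^+(1)=1$ and $\chi^+(a)=0$. In particular, $1$ is not in the span of the $a_i$ modulo $\hbar$. So for every $\xi^+\in(N^+)^\perp$ there is a functional $\psi^+$ with $\psi^+(1)=0$ and $\psi^+(a)=\xi^+$. Define $\chi^-$ and $\psi^-$ similarly. The functional $\psi^+\otimes\chi^-+\chi^+\otimes\psi^-$ sends $u_e$ to $c_e\xi^++c_e'\xi^-$, which is an arbitrary element of $\g_e$.

Apply the tensor product of four such functionals to the second statement of \eqref{eq.int2}. Since $\Phi$ is multilinear in the $u_e$, we get
$$
[\g_{(1,0)},\g_{(2,0)}]\otimes[\g_{(1,1)},\g_{(2,1)}]=0.
$$
The centralizer of a nonzero element of $\mathfrak{sl}_2(k)$ is a line, so neither factor vanishes. This is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm.bound}}

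We return to the manifold $V$ of Section \ref{sub.begin}, and extract from it the series forbidden by Theorem \ref{thm.alg}.

Triangulate $\pt V$, using the same triangulation on $Y_e^+$ and $Y_e^-$. Replace $V$ by a finite complex which is homotopy equivalent to it relative to $\pt V$. Choose a spanning forest $\f$ with two components, one through each base point. We ask that it meet $Z$ in two trees, and meet each torus, each $C_v$ and each $Y_e^\pm$ in a tree, the same tree for $Y_e^+$ and $Y_e^-$.

In $C_v$ we let $\f$ contain the usual arcs to the boundary tori. Filling in $\mu_v$ turns $C_v$ into the exterior of a four-component unlink. So $\pi_1(C_v)$ modulo $\mu_v$ is free on the meridians of $L_1,l_1,L_2,l_2$. In this free group the four longitudes are trivial, and
\begin{equation}\label{eq.bor}
\lambda_v\ \text{ is conjugate to }\ [w_{(1,v)},w_{(2,v)}]^{\pm1},
\end{equation}
where $w_{(i,v)}$ is the product of the meridians of $L_i$ and $l_i$.

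\smallskip
{\em The walls.} Orient $Y_e$ as $Y_e^+$, orient $T_e$ as its boundary, and use the basis $\alpha_e,\beta_e$. Lemma \ref{lem.pot}(b) applies. Choose coordinates $(a_e,y)$ on a chart so that $y$ restricts to algebraic coordinates on $\{A=1\}$, whose tangent space is $U_e$. Working modulo $(a_e)^2$, write
$$
P_{Y_e}=P^0(y)+\kappa(a_e,q(y)).
$$
The curvature ideal on $\{A=1\}$ is $I_0=(\pt_yP^0)$. Let $q_e(y)$ be the algebraic function $\hat B$ on $\{A=1\}$. By Lemma \ref{lem.pot}(b) and \eqref{eq.darboux}, $q\equiv q_e\bmod I_0$. A translation of $y$ by a term linear in $a_e$, with coefficients depending on $y$, therefore makes $q=q_e$.

By Lemmas \ref{lem.theta} and \ref{lem.alg}, there is an algebraic $P_e\equiv P^0\bmod I_0^4$. Since $I_0\subset I+(a_e)$, we have $I_0^j\subset I^{j-1}$ modulo $(a_e)^2$. Thus, modulo $(a_e)^2$,
\begin{equation}\label{eq.wall}
P_{Y_e}\equiv P_e+\kappa(a_e,q_e)\bmod I^3,\qquad I=\bigl(\pt_y(P_e+\kappa(a_e,q_e))\bigr).
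\end{equation}

\smallskip
{\em The piece $Z$.} On its two boundary tori take $\alpha=\lambda_v$ and $\beta=\mu_v$, and denote the pair of $a$-coordinates by $a^Z$. By Lemma \ref{lem.rho}, a chart has coordinates $(a^Z,z)$ and curvature ideal $(a^Z)^2$, and Lemma \ref{lem.pot}(b) applies. The $b$-coordinates vanish when $a^Z=0$, so $P_Z\in(a^Z)^2\cap\m^3$. Its cubic part has the form
$$
Q_0(a^Z)+\sum_{j\geq1}z_jQ_j(a^Z).
$$
Since $(\pt_zP_Z)=(a^Z)^2$, the $Q_j$ with $j\geq1$ span all quadratic forms. So there is a linear substitution $z=z(a^Z)$ which kills the cubic part. On the subspace $z=z(a^Z)$ we then have
\begin{equation}\label{eq.Z}
P_Z\in(a^Z)^4,\qquad \mu_0\equiv\mu_1\equiv1\bmod(a^Z)^2,
\end{equation}
the second statement because the $\mu_v$ have no linear terms.

\smallskip
{\em The manifold $V$.} Restriction to $Z$ defines functions $a^Z,z$ on the scheme of flat connections on $V$. Lift them to a chart of $V$. Since $\lambda_v$ is null-homologous in $C_v$, the function $a^Z$ has no linear term. The differential $dz$ is an isomorphism on the tangent vectors pulled back from $\Gamma_0$. So the equation $z=z(a^Z)$ defines a smooth formal subscheme $\mathcal U$ of the chart, with tangent space $H^1(V;\g)/H^1(\Gamma_0;\g)$. Let $J\subset\m^2$ be its curvature ideal. The components of $o$ still span $J/\m J$, and $(a^Z)^2\subset J$.

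We now change the connection over $\mathcal U$, modulo $J$, on each piece of $\pt V$. By \eqref{eq.Z}, its restriction to $C_v$ factors modulo $J$ through the free group on the four meridians. Lift it to a connection on $C_v$ which is exactly flat and factors through this free group. On the tori of $Z$ and $Y_e^+$ we then have $b=0$, and on the tori of $Y_e^-$ we have $a=0$. Hence $P_{C_v}=0$.

From now on, $a_e$ and $a^Z$ denote the $a$-coordinates of these flat connections on the tori of $Y_e^+$ and $Z$. Modulo $J$, the connections on $Y_e^+$, $Y_e^-$ and $Z$ are pulled back from their charts, along maps of the form
$$
(a_e,y_e^+),\qquad(0,y_e^-),\qquad(a^Z,z(a^Z)).
$$
Use these pullbacks, after changing their $b$-coordinates by elements of $J$ so that they match the connections on the $C_v$. By Lemma \ref{lem.pot}(a), this last change alters the potentials only by elements of $J^2$.

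Since $\pt V$ bounds a 4-chain, Lemma \ref{lem.theta}(a) shows that $P_{\pt V}\in J^2$. This potential is the sum of the potentials of the pieces. The $C_v$ contribute zero, and $Z$ contributes an element of $J^2$ by \eqref{eq.Z}.

By \eqref{eq.H1}, the $a_e$ extend to coordinates $(a,x)$ on $\mathcal U$, with $x\in U$. By \eqref{eq.s}, we may choose $x$ so that the $y^\pm$ satisfy condition (a) of Theorem \ref{thm.alg}. Pass to the quotient ring $\mathcal A[[x]]$. Then \eqref{eq.wall} gives
\begin{equation}\label{eq.value}
\Psi(a,y^+,y^-)\in J^2.
\end{equation}

By \eqref{eq.H2}, the class $o$ of $V$ is determined by its restrictions to the $Y_e^\pm$. So Nakayama's lemma shows that $J$ is generated by the pullbacks of the curvature ideals of the walls. By \eqref{eq.wall}, this means that
\begin{equation}\label{eq.grad}
J=(\nabla),\qquad\text{where }\nabla=(\pt_{y^\pm}\Psi)(a,y^+,y^-).
\end{equation}

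Next, the inclusion $(a^Z)^2\subset J$ shows that every entry of $\lambda_0-1$ times every entry of $\lambda_1-1$ lies in $J$. By \eqref{eq.bor}, the entries of $\lambda_v-1$ generate the same ideal as those of $w_{(1,v)}w_{(2,v)}-w_{(2,v)}w_{(1,v)}$. By \eqref{eq.darboux}, the matrix $w_e$ is, modulo $J$, a unit times the product of $1\pm a_e/c_0$ and $1\pm q_e(y_e^-)$ in some order. Its traceless part is therefore a unit times an expression $u_e$ of the kind allowed in Theorem \ref{thm.alg}, with $b_e=q_e(y_e^-)$. We conclude that
\begin{equation}\label{eq.rel}
\Phi(a,q(y^-))\equiv0\bmod J.
\end{equation}

It remains to improve \eqref{eq.value} to an equality. Write $\Psi=\nabla^TS\,\nabla$ for a matrix $S$, and replace $y=(y^+,y^-)$ by $y+X\nabla$ for an unknown matrix $X$. By Taylor's formula, the new value of $\Psi$ is
$$
\nabla^T\bigl(S+X+X^T\mathcal H(X)X\bigr)\nabla.
$$
The entries of $\mathcal H(X)$ lie in $\m$, because $\Psi$ has order at least three. So the equation $X=-S-X^T\mathcal H(X)X$ can be solved by iteration. The new $y$ is congruent to the old one modulo $J\subset\m^2$, and the new gradient is congruent to $\nabla$ modulo $\m J$. Hence condition (a), \eqref{eq.grad} and \eqref{eq.rel} persist, and now $\Psi=0$.

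All three conditions of Theorem \ref{thm.alg} hold, and $s$ is triangular by Lemma \ref{lem.tri}. This contradiction proves Theorem \ref{thm.bound}, and with it Theorem \ref{thm.main}. \qed

\end{document}
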